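\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\am}{\mathfrak a}
\newcommand{\hh}{\mathfrak h}
\newcommand{\bn}{\mathbf n}
\newcommand{\bm}{\mathbf m}
\newcommand{\br}{\mathbf r}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\la}{\lessapprox}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\numberwithin{equation}{section}

\begin{document}
\parindent 0pc
\parskip 6pt

\title[Failure of the strong comparison principle]{Failure of the strong comparison principle and of unique continuation for the anisotropic $p$-Laplace equation}
\author{Claude}
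\date{Autonomous unpublished manuscript}
\keywords{Strong comparison principle, unique continuation, Finsler $p$-Laplacian, critical set}
\subjclass[2020]{35J92, 35B51, 35B60}

\begin{abstract}
We consider the equation
$$\Delta_p^Hu=\dv\big(H^{p-1}(\nabla u)\nabla H(\nabla u)\big)=0,$$
where $H$ is a $C^\infty$ uniformly convex norm on $\R^N$. For $N\ge45$ and every $p\ne2$ close to $2$ we construct such a norm, close to the Euclidean one, for which the strong comparison principle is false: two different ordered solutions in a ball coincide in half of it. Unique continuation from open sets fails as well, and this happens also for $p=2$.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the anisotropic $p$-Laplace equation
\begin{equation}\label{P}\tag{$\mathcal P_H$}
\Delta_p^Hu:=\dv\big(H^{p-1}(\nabla u)\nabla H(\nabla u)\big)=0\qquad\text{in }\Omega,
\end{equation}
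where $\Omega\subset\R^N$ is a domain, $p>1$, and $H$ is a smooth uniformly convex norm (assumption $(h_H)$ in Section \ref{prel}). Solutions are weak solutions. They are of class $C^{1,\alpha}$, and they are smooth outside the critical set $\{\nabla u=0\}$. Because of this set, two basic properties of harmonic functions are in doubt. The first is the \emph{strong comparison principle}: if $u\le v$ are solutions, then either $u<v$ or $u\equiv v$. The second is \emph{unique continuation}: a solution that vanishes in an open set vanishes identically.

Away from the common critical points of $u$ and $v$ the strong comparison principle holds, see Damascelli \cite{Da}. In this form it enters the asymptotic analysis by Esposito, Montoro, Sciunzi and Vuono \cite{EMSV} of the doubly critical equation
$$-\Delta_p^Hu-\frac{\gamma}{H^\circ(x)^p}u^{p-1}=u^{p^*-1},$$
whose limit profiles have no critical points. Their estimates have since led to the classification of the positive finite energy solutions \cite{Li}. The difficult matter, here and in most qualitative questions on these operators, is to cross the critical set. This was done for equations with a source of strict sign by Damascelli and Sciunzi \cite{DS}; see \cite{Le} for a wider range of $p$, and \cite{Vu} for the anisotropic case. These proofs use the summability of negative powers of $|\nabla u|$, which comes from the sign of the source.

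Without a source much less is known. For the Euclidean norm both properties hold in the plane, by Manfredi \cite{Man}, and Mercuri \cite{Mer} has recently proved unique continuation for axially symmetric solutions. For $N\ge3$ and $p\neq2$ both are well-known open problems, see \cite{GM,Lin,Mer,Fr}. The classical counterexamples to unique continuation, due to Pli\'s \cite{Pl} and Miller \cite{Mi} for linear equations and to Martio \cite{Mar} for quasilinear ones, rely on coefficients that depend on the point. Equation \eqref{P} has no such coefficients. Like the $p$-Laplace equation it is variational, homogeneous, and invariant under translations and dilations.

Our purpose is to show that both properties are nevertheless false for \eqref{P}. We denote by $t$ one of the coordinates of $\R^N$.

\begin{thm}\label{thm:SCP}
Let $N\ge45$. For every $p\ne2$ sufficiently close to $2$ there are a norm $H$ satisfying $(h_H)$ and two solutions $u,v\in C^{1,\alpha}(\overline{B_1})$ of \eqref{P} in $B_1$ such that
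$$u\le v\ \text{ in }B_1,\qquad u\not\equiv v,\qquad u=v=0\ \text{ in }B_1\cap\{t\le0\}.$$
\end{thm}

\begin{rem}
For $p=2$ the difference of two solutions solves a uniformly elliptic linear equation, so the strong comparison principle holds for every norm. Thus, near $2$, it holds for all norms if and only if $p=2$. We have not tried to optimize the dimension. The Euclidean problems remain open, but our results show that a positive answer cannot rest only on the structure that the $p$-Laplacian shares with \eqref{P}.
\end{rem}

The main work is the construction of solutions supported in arbitrarily thin slabs, all for the same norm.

\begin{thm}\label{thm:slab}
Let $N\ge45$, $m\ge2$ and $\tau>0$. For every $p$ sufficiently close to $2$, including $p=2$, there are a norm $H$ satisfying $(h_H)$, with $\|H-1\|_{C^m(S^{N-1})}<\tau$, and constants $C,i_0$ with the following property. For each integer $i\ge i_0$, setting $R=i^6$, equation \eqref{P} has a $C^1$ solution $U_i$ in $B_{R/2}$ such that
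$$U_i=0\ \text{ if }|t|\ge CR^{1/2},\qquad |U_i|+|\nabla U_i|\le e^{R},\qquad|\nabla U_i|\ge e^{-R}\ \text{ if }|t|\le1.$$
\end{thm}

From it we also obtain the following.

\begin{thm}\label{thm:UCP}
Let $N,p,H$ be as in Theorem \ref{thm:slab}. There is a solution of \eqref{P} in $B_1$ that vanishes in $B_1\cap\{t\le0\}$ and is not identically zero in any neighbourhood of the origin.
\end{thm}

As in \cite{Pl,Mi}, our solutions pass through plane waves of higher and higher frequency. The waves are those of Wolff \cite{Wo}. Since there are no coefficients, each change of frequency must be made by an exact solution of the nonlinear equation. Gluing these solutions leaves very small errors, and we absorb them into the norm. Building an integrand on the gradient image of a given function is an idea from regularity theory, see \v Sver\'ak and Yan \cite{SY} and Mooney and Savin \cite{MS}. The obstacle here is that the gradient of an oscillating function takes each direction many times. We overcome it by adding variables and perturbing the solution so that the direction of the gradient records the position. In a different setting, M\'etivier \cite{Met} also encodes variable coefficients in the unknowns.

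The rest of the paper goes as follows.
\begin{itemize}
\item Section \ref{prel} introduces a model norm, its waves, and the links between them.
\item In Section \ref{approx} we build approximate solutions and study their gradient maps.
\item In Section \ref{main} we correct the norm and prove the three theorems.
\item Appendix \ref{app} contains the construction of the links.
\end{itemize}

\section{Preliminaries}\label{prel}

{\bf Notation.} Positive constants $c,C$ may change from line to line. They never depend on the indices $i,j,l$ used below, and they are uniform for $p$ near $2$. Our assumption on the norm, which is stronger than that of \cite{EMSV}, is:
\begin{itemize}
\item[$(h_H)$] $H\in C^\infty(\R^N\setminus\{0\})$ is positive, even and $1$-homogeneous, and $D^2(H^2)$ is positive definite.
\end{itemize}
Besides the linear theory in \cite{GT}, we use three standard facts.
\begin{itemize}
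\item[(F1)] Linear elliptic equations of second order with real Lipschitz principal coefficients and bounded lower order coefficients have the unique continuation property \cite[Section 17.2]{Ho}.
\item[(F2)] If an analytic family of Fredholm operators on a closed disc is invertible on the boundary, its inverse is meromorphic. The total multiplicity of its roots does not change under perturbations that are small on the boundary. If the multiplicity of a root equals the dimension of the kernel, the pole is simple \cite{GS}.
\item[(F3)] On a half-cylinder with closed cross-section, consider an elliptic equation with coefficients independent of the axial variable $t$. If the source is $O(e^{at})$ and the solution is $O(e^{bt})$, where $a<b$ are not real parts of roots of the associated pencil, then the solution is a sum of exponential-polynomial solutions, corresponding to the roots with real part in $(a,b)$, and of a term $O(e^{at})$ \cite{KM}.
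\end{itemize}

We write the points of $\R^N$ as $(s,s',t,y,z,\omega)$, with $y\in\R^5$ and $z\in\R^{N-9}$. The first $36$ coordinates of $z$ form three blocks $z^{[j]}\in\R^{12}$, indexed by $j$ modulo $3$. Put
$$\sigma=s-s',\qquad x=(\sigma,t,y)\in\R^7,\qquad Z=(x,z,\omega),\qquad Y=(\sigma,y,z,\omega).$$
We look for solutions $U=e^sv(Z)$. For gradients we use the linear coordinates
$$\xi_*=\xi_s+\xi_{s'},\qquad\hat\xi=(-\xi_{s'},\xi_t,\xi_y,\xi_z,\xi_\omega),$$
in which $\nabla U=e^s(v,\nabla v)$. If $F$ is even and $p$-homogeneous, then $\dv\nabla F(\nabla U)=e^{(p-1)s}Q_F(v)$, where
$$Q_F(v)=(p-1,\nabla)\cdot\nabla F(v,\nabla v).$$
Let $G=|\xi_*|^pg(\hat\xi/\xi_*)$ and $\phi=\log|v|$. Where $D^2\phi$ has an inverse $(\phi^{ab})$, a direct computation gives
\begin{equation}\label{hodo}
Q_G(v)=|v|^{p-2}v\,\big[\partial_a(\phi^{ab}\partial_b\tilde g)+p(p-1)\tilde g\big],\qquad\tilde g=g\circ\nabla\phi .
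\end{equation}

The first lemma lets us prescribe the interaction of two waves. Here $\Pi$ is the projection on the harmonics $e^{\pm i\theta_1},e^{\pm i\theta_2}$.

\begin{lem}\label{lem:Phi}
Let $\alpha,\beta\in C_c^\infty(\R)$. There is a $2$-homogeneous $\Phi(\xi_0,\xi_1,\xi_2)$, smooth outside the origin, even in each variable and vanishing with its gradient on $\{\xi_1\xi_2=0\}$, with the following property. If $u=a\cos\theta_1+b\cos\theta_2$, $a,b>0$, $q=\log(b/a)$ and $D_0=(1,\partial_{\theta_1},\partial_{\theta_2})$, then
\begin{equation}\label{resp}
\Pi\,D_0\cdot\nabla\Phi(D_0u)=-N_1(q)\,a\cos\theta_1-N_2(q)\,b\cos\theta_2,
\end{equation}
where
\begin{align*}
N_1(q)&=\int_q^\infty e^{2(q-r)}\alpha(r)\,dr+\int_{-\infty}^qe^{r}\beta(r)\,dr,\\
N_2(q)&=\int_{-\infty}^qe^{2(r-q)}\alpha(r)\,dr+\int_q^\infty e^{-r}\beta(r)\,dr.
\end{align*}
For fixed supports $\Phi$ is linear in $(\alpha,\beta)$. It is symmetric in $\xi_1,\xi_2$ if $\alpha,\beta$ are even.
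\end{lem}

\begin{proof}
Take $\rho=\alpha(r_1-r_2)\rho_1(r_1+r_2)+\beta(r_1-r_2)\rho_2(r_1+r_2)$ in $C_c^\infty((0,\infty)^2)$, with $\rho_1,\rho_2$ chosen so that the images of $4\rho\,dr$ and $2e^{r_1+r_2}\rho\,dr$ under $r\mapsto r_1-r_2$ have densities $\alpha$ and $\beta$. Let $\lambda_l=(e^{2r_l}-1)^{1/2}$ and $\psi(r)=\frac12r^2\log|r|-\frac34r^2$, so that $\psi''=\log|r|$. Set
$$\Phi(\xi)=\frac14\sum_{\pm,\pm}\int\psi(\xi_0\pm\lambda_1\xi_1\pm\lambda_2\xi_2)\,\partial_1\partial_2\rho\,dr .$$
Terms that depend on only one of $r_1,r_2$ integrate to zero. This gives the homogeneity and the vanishing on $\{\xi_1\xi_2=0\}$. Where $\xi_1$ or $\xi_2$ is nonzero, the argument of $\psi$ can be taken as a variable of integration; near the other points $\xi\ne0$ it does not vanish. Hence $\Phi$ is smooth.

Let $\lambda=(1,\pm\lambda_1,\pm\lambda_2)$. The function $\psi(\lambda\cdot\xi)$ contributes $(\lambda\cdot D_0)\psi'(\lambda\cdot D_0u)$ to $D_0\cdot\nabla\Phi(D_0u)$. The operator $\lambda\cdot D_0$ multiplies $e^{i\theta_l}$ by $c_l=1\pm i\lambda_l$. So $\lambda\cdot D_0u=A\cos\theta_1'+B\cos\theta_2'$, with $A=ae^{r_1}$, $B=be^{r_2}$ and shifted phases $\theta_l'$. Integrating by parts, the first harmonic in $\theta_1$ of $\psi'(\lambda\cdot D_0u)$ is $A\cos\theta_1'$ times the average
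$$\big\langle2\sin^2\theta_1'\,\log|A\cos\theta_1'+B\cos\theta_2'|\big\rangle=\log\frac A2-\frac12+g\Big(\log\frac BA\Big),$$
where $g(q)=\frac12e^{2q}$ for $q\le0$ and $g(q)=\frac12+q$ for $q\ge0$. This value follows from $\log|\cos\theta-\cos\theta'|=-\log2-2\sum_{n\ge1}n^{-1}\cos n\theta\cos n\theta'$, averaging first in the phase with the larger amplitude. Since $\operatorname{Re}c_1^2=2-e^{2r_1}$, we obtain
\begin{align*}
N_1(q)&=-\int(2-e^{2r_1})\,g(q+r_2-r_1)\,\partial_1\partial_2\rho\,dr\\
&=\int\big(2e^{2r_1}1_{\{r_1-r_2<q\}}+4e^{2(q-r_1+r_2)}1_{\{r_1-r_2>q\}}\big)\rho\,dr.
\end{align*}
This is the stated formula, and $N_2$ is computed in the same way.
\end{proof}

For such a $\Phi$ let $\Phi_{ab}(\xi)=\Phi(|\xi^{ab}|,\xi_{y_a},\xi_{y_b})$, where $\xi^{ab}$ collects the other $N-2$ Euclidean coordinates. By evenness this function is smooth on $\R^N\setminus\{0\}$. Our model integrand is
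\begin{equation}\label{F0}
F_0=\frac1p\Big(|\xi|^2+2\varepsilon_0\Phi^0_{12}+2\varepsilon_1\big(\Phi^1_{13}+\Phi^1_{23}+\Phi^1_{34}+\Phi^1_{45}+\Phi^1_{53}\big)\Big)^{p/2},
\end{equation}
with $\Phi^0$ symmetric. We write $Q=Q_{F_0}$. Its linearization at the function under discussion is denoted by $L$, and the solutions of $Lw=0$ are called \emph{Jacobi fields}. The integrand is invariant under rotations of the $(s,t)$-plane and is even in each Euclidean coordinate. Hence, if a solution and one of its Jacobi fields are independent of a Euclidean coordinate, the product of the field and that coordinate is again a Jacobi field.

The function $e^sf(y_1)$ is $p$-harmonic if $(\varrho^{p-2}f')'+(p-1)\varrho^{p-2}f=0$, where $\varrho^2=f^2+f'^2$; compare \cite{Wo}. Solve this equation with $f(0)=1$, $f'(0)=0$ up to the first zero, reflect, and rescale the period to $2\pi$. We get an even $f$ with $f(\theta+\pi)=-f(\theta)$ and $f^2+f'^2>0$, and a number $c_p$. Both are smooth in $p$, with $f=\cos$ and $c_p=1$ for $p=2$, and
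$$E=e^{-\kappa t}f(ky_a),\qquad1+\kappa^2=c_p^2k^2,$$
solves $Q(E)=0$. We call $E$ a \emph{wave}, with frequency $k$, phase $\theta=ky_a$ and amplitude $\am=e^{-\kappa t}$. Let
$$k_j=(1+\varepsilon_0)^{1/2}(1+\varepsilon_1)^{|j|/2},\qquad j\in\mathbb Z.$$
For $j=0,1,2,\dots$ let $E_j^+$ be the wave with frequency $k_j$, with $\kappa>0$, and with $a=2,3,4,5,3,4,5,\dots$ respectively. Let $E_j^-$ be its image under the \emph{mirror} $t\mapsto-t$, $y_1\leftrightarrow y_2$, which preserves $F_0$.

Functions of one or two phases will always be $2\pi$-periodic, and they will change sign when all phases are shifted by $\pi$. Given two waves $E_-,E_+$ with phases $\theta_1,\theta_2$, let $k$ be the smaller frequency and $\am(t)$ the smaller amplitude. A \emph{link} from $E_-$ to $E_+$ is a smooth solution $W(t,\theta_1,\theta_2)$ of $Q(W)=0$ such that
\begin{equation}\label{link}
\begin{gathered}
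c\,\am\le|W|+k^{-1}|\nabla W|\le C\am,\qquad|\nabla^nW|\le C_nk^{C_n}\am,\\
|\nabla^n(W-E_\pm)|\le C_nk^ne^{-\gamma k|t|}\am\quad\text{for }\pm kt\ge C,
\end{gathered}
\end{equation}
where $\gamma>0$ is fixed. In \emph{own units}, that is, after multiplying all variables by $k$, the factor $e^s$ becomes $e^{\delta s}$ with $\delta=1/k$, and $k^{-p}L$ becomes
\begin{equation}\label{Lown}
((p-1)\delta,\nabla)\cdot A\,(\delta,\nabla),\qquad A=D^2F_0(\delta W,\nabla W).
\end{equation}
The eigenvalues of $\am^{2-p}A$ lie between $ck^{-|p-2|}$ and $Ck^{|p-2|}$.

For a wave, $\cP(E)$ is the space of products of $\am$ and a polynomial in $Z$ whose coefficients are smooth functions of $\theta$. For a link, $\cP(W)$ is the space of functions
$$\chi_-V_-+\chi_+V_++\tilde w,\qquad V_\pm\in\cP(E_\pm).$$
Here $\chi_\pm$ is a smooth partition of unity with $\chi_\pm=1$ for $\pm kt\ge1$, and $\tilde w$ is a polynomial in $Y$ whose coefficients are functions of $(t,\theta_1,\theta_2)$ with all derivatives $O(\am e^{-\gamma'k|t|})$ for every $\gamma'<\gamma$. We call $V_\pm$ the \emph{ends}. The spaces $\cP'$ are defined with $\am^{p-1}$ in place of $\am$.

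\begin{prop}\label{prop:links}
There are $\varepsilon_0,\varepsilon_1,\gamma>0$ and, for every $p$ close to $2$, functions $\Phi^0,\Phi^1$, such that the perturbation of $|\xi|^2$ in \eqref{F0} is as small in $C^m(S^{N-1})$ as we wish and the following holds.
\begin{itemize}
\item[(i)] There is a link $W_0$ from $E_0^-$ to $E_0^+$, called the \emph{ridge}. For $j\ge1$ there is a link $W_j$ from $E_{j-1}^+$ to $E_j^+$. These links and their mirror images $W_{-j}$ are called \emph{steps}.
\item[(ii)] For a step, in own units, let $\gamma'\in[\gamma/2,\gamma]$ and let $h_0,h$ be functions of $(t,\theta_1,\theta_2)$ with $|h_0|+|h|\le\am^{p-1}e^{-\gamma'|t|}$. Then $Lw=h_0+\dv h$ has exactly one solution $w(t,\theta_1,\theta_2)=O(\am e^{-\gamma'|t|})$, and $|w|\le Ck^{|p-2|}\am e^{-\gamma'|t|}$.
\item[(iii)] For the ridge, let $L(\zeta)=e^{-\zeta\sigma}Le^{\zeta\sigma}$ act on functions $w(t,\theta_1,\theta_2)=O(\am e^{\gamma_0|t|})$, with a suitable $\gamma_0>0$. Then $L(\zeta)^{-1}$ is meromorphic near $0$. On functions odd in $\theta_a$ and even in the other phase its pole at $0$ is simple, and the range of the residue is spanned by $\partial_{y_a}W_0$. If $w$ has this growth and $Lw\in\cP'(W_0)$, then $w\in\cP(W_0)$.
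\end{itemize}
\end{prop}

The proof is in Appendix \ref{app}.

\section{Approximate solutions and their gradient maps}\label{approx}

We begin with the linearized equation.

\begin{lem}\label{lem:solve}
For a wave and for the ridge, $L:\cP\to\cP'$ has a linear right inverse. For a step, let $h\in\cP'$ and let $V_\pm$ solve the linearized equations at $E_\pm$ with the ends of $h$ as sources. Then $Lw=h$ has exactly one solution in $\cP$ with ends $V_\pm$. For data of bounded degree, these solution operators have bounds that are polynomial in $k$, and they preserve independence of $z$ or of $\omega$. Finally, the Jacobi fields in $\cP(E)$ that depend only on $(t,\theta)$ are the combinations of $E$ and $E_{y_a}$.
\end{lem}

\begin{proof}
For a wave, let $L(\zeta)=e^{-\zeta t}Le^{\zeta t}$ act on products of $\am$ and a function of $\theta$. For $p=2$, in own units, this is $(\zeta-\kappa)^2+\delta^2+\partial_\theta^2$, with $\kappa^2+\delta^2=1$ and $|\kappa|\ge c$. Its root $\zeta=0$ has multiplicity two. For $p$ near $2$ the kernel still contains $E$ and $E_{y_a}$. By (F2) the pole is simple, with uniform bounds, and this proves the last assertion. The function
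$$n!\operatorname*{Res}_{\zeta=0}\ \zeta^{-n-1}e^{\zeta t}L(\zeta)^{-1}h$$
solves $Lw=t^nh$. For the ridge we use the same formula with $\sigma$ in place of $t$. The coefficients of the powers of $\sigma$ lie in $\cP(W_0)$ by Proposition \ref{prop:links}(iii), applied from the highest power down. For a step we subtract $\chi_-V_-+\chi_+V_+$ and use Proposition \ref{prop:links}(ii). Monomials in the remaining variables are handled by induction, since their commutators with $L$ have lower degree. Derivatives are bounded by Schauder estimates and \eqref{link}.
\end{proof}

Let $R=i^6$ with $i\ge i_0$. Define
$$t_0=0,\qquad t_{j+1}=t_j+(R/k_j)^{1/2}\ \ (j\ge0),\qquad t_{-j}=-t_j,\qquad T=\lim_{j\to\infty}t_j\le CR^{1/2}.$$
Translate each link $W_l$ to $t=t_l$, and multiply the steps by constants so that consecutive links have a common end. The amplitudes then form a continuous function $\am$ on $(-T,T)$, with $\am(0)=1$. The \emph{cells} are $I_0=[t_{-1},t_1]$, and $I_j=[t_j,t_{j+1}]$, $I_{-j}=-I_j$ for $j\ge1$. The \emph{model} $S_j$ of the cell $I_j$ is the corresponding wave if $j\ne0$, and is the ridge if $j=0$.

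We \emph{glue} functions attached to the links by a partition of unity in $t$ that varies only in the middle thirds of the intervals $[t_l,t_{l+1}]$. Gluing the links themselves gives a function $\bar v(x)$. A Jacobi field in $\cP(S_j)$ is continued to the two adjacent steps by Lemma \ref{lem:solve}, with zero as the far end, and by zero to the links beyond.

In the cell $I_j$ we write
\begin{gather*}
k=k_j,\qquad d=k\min_l|t-t_l|,\qquad\Theta=k^{2|p-2|},\\
\mu=\mu_{ij}=\exp(-R^\eta-k^\eta),\qquad\ell=\ell_0+\eta^{1/2}k^\eta .
\end{gather*}
The parameters are chosen in this order: $\eta$ small, then $p$ with $|p-2|\le\eta/4$, then $\ell_0$ large, and last $i_0$ large. Note that $\Theta/\ell$ is uniformly small when $\ell_0$ is large. We write $A\la B$ if $|A|\le\mu^{-\varsigma}B$, where $\varsigma$ is independent of $i,j$ and can be made arbitrarily small by these choices. Constants and powers of $Rk$ are $\la1$. So are $e^{C\ell}$ and $(\mu_{i,j\pm1}/\mu_{ij})^{\pm C}$ for $C$ independent of $\eta$, because
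\begin{equation}\label{ratio}
|\log(\mu_{i,j\pm1}/\mu_{ij})|\le C\eta k^\eta .
\end{equation}
A quantity is \emph{flat} if, for every $n$, it is at most $\mu^n$ once $\mu$ is small enough.

The next lemma provides Jacobi fields from which the point $x$ can be read. Let
$$\mathcal G_{ij}=\{x:\ t\in I_j,\ d>\ell,\ |\bar v|>\am/2,\ |(\sigma,y)|<4R\}.$$

\begin{lem}\label{lem:read}
There are vectors $\bn=(\bn_1,\dots,\bn_4)$ and $\bm=(\bm_1,\dots,\bm_7)$ of Jacobi fields in $\cP(S_j)$, depending only on $x$ and with $\bn_1=S_j$, whose glued continuations satisfy
\begin{equation}\label{read}
|x-x'|\la\Big|\frac{(\bn,\bm)}{\bar v}(x)-\frac{(\bn,\bm)}{\bar v}(x')\Big|
\end{equation}
whenever $x\in\mathcal G_{ij}$, $t'\in I_{j-1}\cup I_j\cup I_{j+1}$, $|(\sigma',y')|<4R$ and $|\bar v(x')|\ge c\,\am(t')$.
\end{lem}

\begin{proof}
Let $E$ be a wave in the variable $y_a$. Put $\varkappa=(1+\kappa^2)^{1/2}$, $E'=E_{y_a}/\varkappa$, $X_1=(\sigma-\kappa t)/\varkappa$ and $X_2=(\kappa\sigma+t)/\varkappa$. On the $(s,t,y_a)$-space the integrand is Euclidean, and $s'E$, $s'E'$ solve the linearized equation in $\R^N$. So dilations and rotations show that
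\begin{equation}\label{fields}
X_1E+y_aE',\qquad y_aE-X_1E',\qquad X_2E,\qquad y_bE\quad(b\ne a)
\end{equation}
are Jacobi fields, and so is $X_2E'$. For $j\ne0$ we take $\bn=(E,E',0,0)$ and let $\bm$ be the list \eqref{fields}.

For the ridge $W$ we take $\bn=(W,W_t,W_{y_1},W_{y_2})$, and $\bm$ consists of
\begin{gather*}
\sigma W+tW_t+y_1W_{y_1}+y_2W_{y_2},\qquad tW-\sigma W_t,\qquad y_bW\quad(b=3,4,5),\\
y_aW+c_a\sigma W_{y_a}+r_a(t,\theta_1,\theta_2)\quad(a=1,2).
\end{gather*}
The last two exist by the residue formula and the simple pole in Proposition \ref{prop:links}(iii). By the last assertion of Lemma \ref{lem:solve}, at each end these seven fields agree with \eqref{fields} up to nonzero factors, combinations of $E,E'$, and a multiple of $X_2E'$ added to the second field of \eqref{fields}.

We claim that, after gluing,
\begin{equation}\label{struct}
\bm=\cA(x)\bn+\br,\qquad|\bn|\le C\am,\qquad k|\br|+1_{\{d\ge C\}}|\nabla\br|\le C\Theta e^{-\gamma d/2}\am,
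\end{equation}
where $\cA$ is an affine matrix function with bounded coefficients. On any link, the ends of the four fields $W$, $W_t/k$, $W_{\theta_1}$, $W_{\theta_2}$ span all pairs of combinations of $E_\pm,E_\pm'$, with uniform bounds. For the ridge this determines $\cA$ so that $\br$ is periodic with zero ends. For a wave $\cA$ is given by \eqref{fields}.

On an adjacent step, uniqueness shows that $\bn$ is a bounded combination of those four fields, and that $\br$ is the decaying periodic solution of $L\br=-[L,\cA]\bn$. This source decays at both ends. In the notation \eqref{Lown}, $A(\delta,\nabla)\bn$ is a combination of $\nabla F_0(\delta W,\nabla W)$ and its first derivatives. Hence the source has the form $h_0+\dv h$ with data of size $Ck^{|p-2|}$. Proposition \ref{prop:links}(ii) and interior estimates give \eqref{struct}.

Now let $\Delta$ be the right-hand side of \eqref{read}, and $\nu=(\bn/\bar v)(x)$. For a fixed value of $E'/E$, the fields \eqref{fields} divided by $E$ define a linear map of $x$ whose inverse has norm at most one. As $d>\ell_0$ at $x$, the linear part of $\cA(\cdot)\nu$ therefore has a bounded inverse. Thus
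\begin{equation}\label{boot}
|x-x'|\le CR\Delta+C\,|(\br/\bar v)(x)-(\br/\bar v)(x')|.
\end{equation}
We may assume that $Rk\Delta$ is small, since $|x-x'|\le CR$. Then \eqref{boot} gives $k|x-x'|\le C\Theta\le\ell/2$, so $d\ge\ell/2$ on the segment $[x,x']$. Using \eqref{boot} again, $k|x-x'|$ is small, so $|\bar v|\ge\am/4$ on the segment. There $|\nabla(\br/\bar v)|\le C\Theta e^{-\gamma\ell/4}$, and the last term of \eqref{boot} is absorbed.
\end{proof}

We now define the approximate solutions. Choose distinct positive integers $\iota_{ij}\le C(i+|j|)^2$, and numbers $b_{ij}\in[1,2]$ to be fixed below. On $S_j$ consider the Jacobi field
$$V_1=\mu\,z^{[j]}\cdot(\iota_{ij}\bn_1,\bn,\bm)+b_{ij}\mu^{7/4}\big(\tfrac12|z|^2\bn_1+r'\big)+\mu^{10}\big(\tfrac12\omega^2\bn_1+r''\big),$$
where $r'(x),r''(x)$ are provided by Lemma \ref{lem:solve}. With the same lemma we solve
\begin{equation}\label{rec}
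LV_n=-\sum_{h\ge2}\ \sum_{n_1+\dots+n_h=n}\frac1{h!}Q^{(h)}[V_{n_1},\dots,V_{n_h}],\qquad n\ge2,
\end{equation}
where $Q^{(h)}$ is the $h$-th differential of $Q$. On each step we start from the sum of the continuations of the two adjacent fields $V_1$. We then solve \eqref{rec}, prescribing as ends the terms $V_n$ of the two adjacent cells. This is possible because $Q^{(h)}$ maps $\cP^h$ to $\cP'$ and commutes with taking ends.

On $\{|Y|\le4R\}$, the term $V_n$ and any fixed number of its derivatives are bounded by $C_n(Rk)^{C_n}\tilde\mu^n\am$, where $\tilde\mu$ is the largest of the neighbouring values of $\mu$. On each link we truncate $W+\sum V_n$ at an order that tends to infinity slowly enough as $\mu\to0$, and we glue. Call the result $v=v_i$. In the middle thirds the two truncated series differ by a flat multiple of $\am$, since $\exp(-c(Rk)^{1/2})$ is flat. By Taylor's formula and \eqref{link},
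\begin{equation}\label{flat}
\am^{1-p}\big(|Q(v)|+|\nabla Q(v)|\big)\quad\text{is flat}.
\end{equation}
Also $|\nabla^nv|\le C_n\mu^{-1}\am$ for every $n$, and
\begin{equation}\label{exp}
v=\bar v+z\cdot M+\tfrac12|z|^2\Gamma+\tfrac12\omega^2\Gamma'+v'+v''.
\end{equation}
Here $M,\Gamma,\Gamma',v'$ depend only on $x$ and, together with their derivatives up to order six,
\begin{gather*}
M\la\mu\am,\qquad\Gamma,v'\la\mu^{7/4}\am,\qquad\Gamma'\la\mu^{10}\am,\\
v''\la\mu^2\am,\qquad\partial_\omega v''\la\mu^{11}\am .
\end{gather*}
The last bound holds because $V_n$ is $n$-linear in the fields $V_1$. In the cells $I_{j-1},I_j,I_{j+1}$ the block $[j]$ of $M$ is $\mu_{ij}(\iota_{ij}\bn_1,\bn,\bm)$, formed with the fields of $S_j$. On $\mathcal G_{ij}$ the fields $\bn_1$ of the two neighbouring cells are $O(e^{-\gamma\ell/2}\am)$. By \eqref{ratio} their contribution is negligible there, so that
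\begin{equation}\label{Gam}
\mu^{-7/4}\frac\Gamma{\bar v},\quad\mu^{-7/4}\frac{\partial}{\partial b_{ij}}\frac\Gamma{\bar v},\quad\mu^{-10}\frac{\Gamma'}{\bar v}\quad\text{lie in }\big[\tfrac12,3\big]\text{ on }\mathcal G_{ij}.
\end{equation}

On $\mathcal G_{ij}$ define
$$J=D(M/\bar v),\qquad\Sigma=D^2\log|\bar v|-(\bar v/\Gamma)J^TJ,$$
and let $s(\Sigma)$ be the smallest modulus of an eigenvalue of $\Sigma$. By \eqref{read}, the least eigenvalue of $J^TJ$ is $\gtrapprox\mu^2$. By \eqref{Gam}, all eigenvalues of $\Sigma$ increase with $b_{ij}$ at a rate $\gtrapprox\mu^{1/4}$. So, if the $b_{ij}$ are independent and uniformly distributed, the set
$$\mathcal B_{ij}=\{x\in\mathcal G_{ij}:s(\Sigma)<2\mu^{1/3}\}$$
has expected measure $\la\mu^{1/12}$. For $i_0$ large we have $\sum_{i,j}\mu_{ij}^{1/30}<1$. By Markov's inequality we can therefore fix the $b_{ij}$ so that
\begin{equation}\label{bad}
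|\mathcal B_{ij}|\le\mu_{ij}^{1/24}\qquad\text{for all }i,j.
\end{equation}
Let $\phi=\log|v|$ and $\mathcal O_{ij}=\{Z:\ x\in\mathcal G_{ij},\ s(\Sigma)>\mu^{1/3},\ |Y|<4R\}$.

\begin{prop}\label{prop:gauss}
Let $Z\in\mathcal O_{ij}$ and $\xi=(v_i,\nabla v_i)(Z)$.
\begin{itemize}
\item[(i)] If $t'\in I_{j-1}\cup I_j\cup I_{j+1}$, $|Y'|<4R$, and $(v_i,\nabla v_i)(Z')$ is parallel to $\xi$, then $Z'=Z$.
\item[(ii)] $D^2\phi$ is invertible on $\mathcal O_{ij}$. We have $1/\phi^{\omega\omega}\la\mu^{10}$ in $C^3$, and all other entries satisfy $\phi^{ab}\la\mu^{-6}$ in $C^2$.
\item[(iii)] Let $Z'$ lie over the cell $(i',j')$, with $|Y'|\le i'^6$, and let $\mu'=\mu_{i'j'}$. Suppose that a vector within distance $\mu'^2\am(t')$ of $(v_{i'},\nabla v_{i'})(Z')$ is parallel to $\xi$. Then either $i'=i$ and $|j'-j|\le1$, or $\mu_{ij}\le\mu'^{3/2}$.
\end{itemize}
\end{prop}

\begin{proof}
(i) We have $|\nabla v|\le Ck|v|$ at $Z$, hence at $Z'$. So \eqref{link} gives $|\bar v(x')|\ge c\,\am(t')$. At both points \eqref{exp} yields $\nabla_z\phi-M/\bar v\la\mu^{7/4}$. Since $\nabla\phi(Z)=\nabla\phi(Z')$, Lemma \ref{lem:read} gives $|x-x'|\la\mu^{3/4}$.

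Consider the average of $D^2\phi$ on the segment $[Z,Z']$. By \eqref{exp}, its block in the variables $(x,z)$ is
$$\begin{pmatrix}D^2\log|\bar v|+O(\mu^{3/4})&J^T+O(\mu^{7/4})\\J+O(\mu^{7/4})&(\Gamma/\bar v)I+O(\mu^2)\end{pmatrix},$$
with the main terms evaluated at $x$ and $O$ understood in the sense of $\la$. The Schur complement of the lower block is $\Sigma(x)+O(\mu^{1/2})$. So this matrix has an inverse of norm $\la\mu^{-11/6}$, in particular at most $\mu^{-2}$. The entry $\phi_{\omega\omega}$ is comparable to $\mu^{10}$ by \eqref{Gam}, and the other entries of its row are $\la\mu^{10}$. Hence the whole averaged Hessian is invertible, and $Z'=Z$.

(ii) The case $Z'=Z$ of this computation gives invertibility. If $(\bar\phi^{ab})$ is the inverse of the $(x,z)$-block, its derivatives of order $n\le3$ are $\la\mu^{-2n-2}$. The bounds follow from the formulas
\begin{gather*}
1/\phi^{\omega\omega}=\phi_{\omega\omega}-\phi_{\omega a}\bar\phi^{ab}\phi_{b\omega},\qquad\phi^{a\omega}=-\bar\phi^{ab}\phi_{b\omega}\phi^{\omega\omega},\\
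\phi^{ab}=\bar\phi^{ab}+\phi^{a\omega}\phi^{b\omega}/\phi^{\omega\omega}.
\end{gather*}

(iii) Normalize $|\xi|=1$, and let $\xi^1,\xi^2$ be the first two components in the block $[j]$. Choose $j''\equiv j$ modulo $3$ with $|j''-j'|\le1$. By \eqref{exp} at $Z$ and at $Z'$,
$$|\xi^2|\ge\mu^{1.01},\qquad|\xi^1-\iota_{ij}\xi^2|\le\mu^{1.7},\qquad|\xi^1-\iota_{i'j''}\xi^2|\le\mu'^{1.7}.$$
If $(i',j'')\ne(i,j)$, the two integers differ. Then $\mu^{1.01}\le\mu^{1.7}+\mu'^{1.7}$, which gives $\mu\le\mu'^{3/2}$.
\end{proof}

\section{Proof of the main results}\label{main}

We first quantify \eqref{flat}. Let $\vartheta_{ij}=\mu^{K(\mu)}$, where $K(\mu)$ increases to infinity as $\mu$ decreases to $0$. We take the growth so slow that $K(\mu)\le\log(1/\mu)$, that $K(\mu^2)\le K(\mu)+1$, and that the quantity in \eqref{flat} is at most $\vartheta_{ij}^2$. By enlarging $i_0$ we make all the values $K(\mu_{ij})$ as large as needed.

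Let $\vartheta(t)$ be equal to $\vartheta_{ij}$ at the midpoint of $I_j$, with $\log\vartheta$ affine between midpoints. On $I_j$ we have $\vartheta_{ij}^{1.01}\le\vartheta\le\vartheta_{ij}^{0.99}$ and $|(\log\vartheta)'|\le k$. Let $\Omega_i=\{|t|<T,\ |Y|<R\}$. For a function $h$ on $\Omega_i$, let $\|h\|$ be the supremum of its $C^{1/2}$ norms on balls of radius $1/k$, each divided by the value of $\vartheta\am^{p-1}$ at the centre.

Let $\chi_{ij}(x)$ be the mollification, at scale $\mu^{1/2}$, of the characteristic function of
$$\{x\in\mathcal G_{ij}\setminus\mathcal B_{ij}:\ d>\ell+1,\ |\bar v|>2\am/3,\ |(\sigma,y)|<3R\}.$$
Since $\nabla\Sigma\la1$, it has compact support in $\{x\in\mathcal G_{ij}:s(\Sigma)>\mu^{1/3}\}$. Put $\chi=\sum_j\chi_{ij}$. In this section $L$ is the linearization at $v_i$. The next lemma moves any error into the support of $\chi$.

\begin{lem}\label{lem:move}
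If $\|h\|\le1$, there are functions $w,\varphi$, depending linearly on $h$, such that
\begin{gather*}
Lw+\chi\varphi=h\quad\text{in }\Omega_i,\\
w\la\vartheta\am\ \text{ in }C^{2,1/2},\qquad\nabla^n\varphi\la C_nk^n\vartheta\am^{p-1}\ \text{ for all }n.
\end{gather*}
\end{lem}

\begin{proof}
Let $\bar\ell(t)$ interpolate linearly the values of $\ell$ at the midpoints of the cells, and set
$$\Lambda=\vartheta\am^{p-1}e^{30\bar\ell},\qquad\Lambda_0=\Lambda e^{-12(2\ell-d)^+}.$$
Then $\vartheta\am^{p-1}\le\Lambda_0\le\Lambda\la\vartheta\am^{p-1}$ and $|(\log\Lambda)'|\le3k$. Let $\mathcal M$ denote, in each cell, a symmetric mollification at scale $\varrho/k$, with $\varrho$ small and fixed. We claim that
\begin{equation}\label{obs}
\|\Lambda_0\psi\|_2\le C\|\Lambda\mathcal M(\chi\psi)\|_2+C\|\Lambda\am^{2-p}L^*\psi\|_2
\end{equation}
for all $\psi\in C_c^\infty(\{|t|<T,\ |Y|<2R\})$. We prove local estimates in own units.

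First consider the part of $\{d<2\ell+1\}$ around a step $W_l$ with $|l|\ge l_0$. Let $\zeta(t)$ be a cut-off supported there and equal to $1$ for $d\le2\ell$. The operator has the form \eqref{Lown}. Testing $L^*\psi$ with $\zeta^2\psi$, we get
$$\int\am^{p-2}|\nabla(\zeta\psi)|^2\le C\Theta^4\int\am^{p-2}(\zeta'^2+\delta^2\zeta^2)\psi^2+C\Theta\int\zeta^2|\psi\,L^*\psi|.$$
The weight $\am^{p-2}$ is monotone here, so Poincar\'e's inequality in $t$ holds with this weight and with constant $C\ell^2$. For $l_0$ large, $\delta\ell\Theta^2$ is small and the term containing $\delta$ is absorbed. Since $(C\ell\Theta)^Ce^{C|p-2|\ell}\le e^\ell$, we conclude that
$$\|\psi\|_{L^2(d<\ell)}\le e^\ell\big(\|\psi\|_{L^2(2\ell<d<2\ell+1)}+\|\am^{2-p}L^*\psi\|_{L^2(d<2\ell+1)}\big).$$
The values of $\ell$ on the two sides of the step have ratio close to $1$, so $\sup_{d<\ell}\Lambda_0\le e^{-2\ell}\inf_{d<2\ell+1}\Lambda$. Hence these layers $\{d<\ell\}$ contribute to $\|\Lambda_0\psi\|_2$ at most $\frac14\|\Lambda_0\psi\|_2$ plus the right-hand side of \eqref{obs}.

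Cover the rest by balls $B$ whose doubles have bounded overlap. We take the radius equal to $20$, except near the links with $|l|<l_0$, where it is a larger constant. In this way each $B$ contains a ball $B'$ of fixed radius such that $d>\ell+1$ and $|\bar v|>2\am/3$ on $3B'$. On $2B$ the operator $\am^{2-p}L^*$ is uniformly elliptic and its coefficients are uniformly bounded in $C^2$. By compactness and (F1), for every $\epsilon>0$,
$$\|\psi\|_{L^2(B)}\le\epsilon\|\psi\|_{L^2(2B)}+C_\epsilon\big(\|\psi\|_{L^2(B')}+\|\am^{2-p}L^*\psi\|_{L^2(2B)}\big).$$
By Sobolev's inequality,
$$\|\psi-\mathcal M(\chi\psi)\|_{L^2(B')}\le C\big(\varrho+\|1-\chi\|_{L^{N}(2B')}\big)\|\psi\|_{H^1(2B')}.$$
By \eqref{bad}, the factor in brackets is as small as we wish if $\varrho$ is small and $i_0$ is large. So Caccioppoli's inequality allows us to replace $\psi$ by $\mathcal M(\chi\psi)$ in the norm over $B'$, at the price of doubling $\epsilon$. The weight $\Lambda_0$ is comparable to a constant on each $2B$. Summing over the balls, with $\epsilon$ small, proves \eqref{obs}.

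Extend $h$ to $|Y|<2R$ by radial projection in $Y$. Then $\|h/\Lambda_0\|_2\le CR^C$. By \eqref{obs} and the Riesz theorem there are $w$ and $\varphi_0$, linear in $h$, such that $Lw+\chi\mathcal M\varphi_0=h$ and
$$\|\am^{p-2}w/\Lambda\|_2+\|\varphi_0/\Lambda\|_2\le CR^C.$$
Take $\varphi=\mathcal M\varphi_0$. The bound for $w$ follows from interior Schauder estimates, whose constants are polynomial in $k$ by \eqref{link}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slab}]
Let $h=(h_i)_{i\ge i_0}$ with $\sup_i\|h_i\|\le1$, and let $w_i,\varphi_i$ be given by Lemma \ref{lem:move}. On $\mathcal O_{ij}$ solve the ordinary differential equation
$$\partial_\omega(\phi^{\omega\omega}\partial_\omega\tilde g)=\frac{\chi_{ij}\varphi_i}{|v_i|^{p-2}v_i},\qquad\tilde g=\partial_\omega\tilde g=0\ \text{ for }\omega=0.$$
Multiply $\tilde g$ by a cut-off in $Y$ equal to $1$ for $|Y|\le2R$ and to $0$ for $|Y|\ge3R$. Then $\tilde g$ has compact support in $\mathcal O_{ij}$. By Proposition \ref{prop:gauss}, $\nabla\phi$ is a diffeomorphism of $\mathcal O_{ij}$ onto an open set. Let $g=\tilde g\circ(\nabla\phi)^{-1}$, extended by zero, and
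$$G_{ij}(\xi)=|\xi_*|^pg(\hat\xi/\xi_*).$$
This function is even, $p$-homogeneous, smooth outside the origin, and linear in $h$. By the chain rule,
\begin{equation}\label{Gn}
\|G_{ij}\|_{C^n(S^{N-1})}\le C_n\mu^{-C_n}\vartheta_{ij}^{0.99}\qquad\text{for every }n.
\end{equation}
Hence $G=\sum_{i,j}G_{ij}$ converges in $C^\infty(S^{N-1})$, and it is as small in $C^m$ as we wish when $i_0$ is large.

Define $\mathcal T_i(h)$ by
\begin{equation}\label{fix}
Q_{F_0+G}(v_i+w_i)=Q(v_i)+h_i+\mathcal T_i(h)\qquad\text{in }\Omega_i .
\end{equation}
Over the cell $I_j$, the function $\mathcal T_i(h)$ is the sum of three kinds of terms.

(a) The linear term $\sum_{|j'-j|\le1}Q_{G_{ij'}}(v_i)-\chi\varphi_i$. By Proposition \ref{prop:gauss}(i), $Q_{G_{ij'}}(v_i)$ vanishes here outside $\mathcal O_{ij'}$, so only $j'=j$ contributes. By \eqref{hodo}, what remains consists of the terms of \eqref{hodo} that do not contain $\phi^{\omega\omega}$. Proposition \ref{prop:gauss}(ii) gives $\tilde g\la\mu^{10-3/2}\vartheta$ in $C^3$. So these terms are $\la\mu^{5/2}\vartheta\am^{p-1}$ in $C^1$.

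(b) The quadratic terms $Q(v_i+w_i)-Q(v_i)-Lw_i$ and $Q_{G_{ij'}}(v_i+w_i)-Q_{G_{ij'}}(v_i)$, with $|j'-j|\le1$. By \eqref{link} and \eqref{Gn}, their local $C^{1/2}$ norms and their Lipschitz constants with respect to $h$ are at most $\mu^{-C}\vartheta_{ij}^{1.9}\am^{p-1}$.

(c) The terms $Q_{G_{i'j'}}(v_i+w_i)$ for all other pairs $(i',j')$. By Proposition \ref{prop:gauss}(iii) they vanish unless $\mu'=\mu_{i'j'}\le\mu^{3/2}$. In that case $\vartheta_{i'j'}\le\vartheta_{ij}^{3/2}$, so their norms and Lipschitz constants are at most
$$\mu'^{-C}\vartheta_{i'j'}^{0.99}\am^{p-1}\le\mu'\vartheta_{ij}^{1.3}\am^{p-1}.$$
These bounds can be summed, because $\sum\mu_{i'j'}<1$.

Thus $\mathcal T(0)=0$ and, for $i_0$ large, $\mathcal T$ has Lipschitz constant at most $\frac12$ on the unit ball. Also $\|Q(v_i)\|\le\frac12$. By the contraction principle there is $h$ for which the right-hand side of \eqref{fix} vanishes for all $i$.

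Put $H=(pF_0+pG)^{1/p}$ and $U_i=e^s(v_i+w_i)$. The function $H$ is as close to the Euclidean norm in $C^m(S^{N-1})$ as we wish, so it satisfies $(h_H)$. The function $U_i$ solves \eqref{P} for $|t|<T$, $|Y|<R$, and
$$c\,\am e^s\le|\nabla U_i|,\qquad|U_i|+|\nabla U_i|\le Ck\am e^s .$$
For $j\neq0$ we have $\am\le\exp(-c(Rk)^{1/2})$ on $I_j$. Therefore $U_i$, extended by zero for $|t|\ge T$, is of class $C^1$, and its flux vanishes on $\{|t|=T\}$. So it is a weak solution in $B_{R/2}\subset\{|Y|<R\}$, with the stated bounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:UCP}]
Let $R_i=i^6$, let $e_t$ be the unit vector of the $t$-axis, and set
\begin{equation}\label{u}
u(X)=\sum_{i\ge i_0}e^{-2R_i}\,U_i\big(R_i(X-e_t/i)\big),\qquad X\in B_{1/3}.
\end{equation}
The $i$-th term is supported in $\{|t-1/i|\le Ci^{-3}\}$, and these slabs are disjoint if $i_0$ is large. The series converges in $C^1$, so $u$ is a weak solution. It vanishes for $t\le0$, and $\nabla u\ne0$ on each hyperplane $\{t=1/i\}$. A dilation concludes the proof.
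\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SCP}]
Let $u$ be as in \eqref{u}, with $i_0>16$, and let $B=B_{1/4}$. For $0<\epsilon\le1$ let $v$ solve \eqref{P} in $B$ with boundary values $u+\epsilon((t-1/8)^+)^2$. By \cite{To,Lie}, $u$ and $v$ are bounded in $C^{1,\alpha}(\overline B)$ independently of $\epsilon$. By the weak comparison principle, $w=v-u$ satisfies $0\le w\le\epsilon$, and clearly $w\not\equiv0$. Moreover $\dv(A\nabla w)=0$, where $A$ is symmetric with eigenvalues comparable to
$$\varpi=(|\nabla u|+|\nabla w|)^{p-2}.$$
Consider the layers
$$D_i=\big\{|t-1/(i-\tfrac12)|<1/R_i\big\},\qquad D_i'=\big\{|t-1/i|<1/R_i\big\}.$$
In the order of decreasing $t$ they are $D_i,D_i',D_{i+1},\dots$. We have $u=0$ in $D_i$, and $|\nabla u|\ge e^{-3R_i}$ in $D_i'$. Hence $e^{-CR_i}\le\varpi\le e^{CR_i}$ in $D_i'$. If $p>2$, we call $D_i$ the $i$-th insulating layer and $D_i'$ the $i$-th conducting layer. If $p<2$, these roles are played by $D_i'$ and $D_{i+1}$. Let $M_i$ be the supremum of $w$ in and below the $i$-th insulating layer. Since $w=0$ on $\partial B\cap\{t<1/8\}$, weak comparison shows that $M_{i+1}$ is at most the maximum of $w$ on the middle hyperplane of the $i$-th conducting layer.

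Let $\zeta(t)$ be $0$ above the $i$-th insulating layer, $1$ below it, and affine in it. If $p>2$, we test with $\zeta^pw$. As $\varpi=|\nabla w|^{p-2}$ in $D_i$, Young's inequality gives
$$\int_B\zeta^p\varpi|\nabla w|^2\le CR_i^pM_i^p,\qquad\text{hence}\qquad\int_{B\cap D_i'}|\nabla w|^2\le e^{CR_i}M_i^p .$$
If $p<2$, we test with $\zeta^2w$ and obtain
$$\int_B\zeta^2\varpi|\nabla w|^2\le e^{CR_i}M_i^2,\qquad\text{hence}\qquad\int_{B\cap D_{i+1}}|\nabla w|^p\le e^{CR_i}M_i^2 .$$
Extend $w$ by zero outside $B$ in the conducting layer. In the first case it is a subsolution of a linear equation with ellipticity ratio at most $e^{CR_i}$. In the second case it is a subsolution of \eqref{P}. We apply Poincar\'e's inequality in a direction parallel to the layer, and then Moser's local bound for subsolutions, whose constant is polynomial in the ellipticity ratio. In both cases this gives
$$M_{i+1}\le e^{Ci^6}M_i^{q},\qquad q=\max\{p/2,2/p\}>1 .$$
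Therefore
$$q^{-i}\log M_i\le q^{-i_0}\log\epsilon+C\sum_{n\ge i_0}q^{-n}n^6\le-1$$
if $\epsilon$ is small. So $M_i\to0$, and $v=u=0$ in $B\cap\{t\le0\}$. A dilation concludes the proof.
\end{proof}

\appendix
\section{}\label{app}

Here we prove Proposition \ref{prop:links}. We first find the links for $p=2$, by perturbing solutions of two systems of ordinary differential equations, and then we vary $p$. We identify a function in the range of $\Pi$ with its complex amplitudes $A=(A_1,A_2)$, and we put $\cN(A)=(N_1(q)A_1,N_2(q)A_2)$, where $q=\log|A_2/A_1|$.

\emph{Step 1. The reduced system for the steps.} We choose $\Phi^1$ so that $N_1-N_2\ge2$. Take $0\le\alpha\not\equiv0$ supported in $(0,\infty)$. Its contribution to $N_1-N_2$ is
$$D_\alpha(q)=\int\operatorname{sign}(r-q)e^{-2|q-r|}\alpha(r)\,dr.$$
This function has positive mean for the probability measure $dq/(2\cosh^2q)$, and we normalize the mean to be $3$. Any smooth $D$ that has mean zero and is constant near $\pm\infty$ is the contribution of $\beta=D'/(2\cosh)$: the derivatives agree, and so do the limits at $+\infty$. It suffices to choose such a $D$ with $|D+D_\alpha-3|\le1$.

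For $\kappa_1\in[c,1]$ and $\lambda_1\in[\frac12,1]$, let $A=(a,b)$ solve
\begin{equation}\label{ode1}
-2\kappa_1\dot A=\cN(A)+(0,\lambda_1A_2),\qquad a(0)=b(0)=1,
\end{equation}
where the dot is $d/d\tau$. Then $\dot q\ge\frac12$. The linearized system in $\mathbb C^2$ has the basis
\begin{equation}\label{basis}
A,\qquad\dot A,\qquad(ia,0),\qquad(0,ib).
\end{equation}
At each end, a two-dimensional space of its solutions is $O((a+b)e^{-|\tau|/2})$, and the other solutions have size $a+b$. The relative limits of the dominant component at $-\infty$ and $+\infty$ are, for \eqref{basis}, $(1,1)$, $(0,-\lambda_1/2\kappa_1)$, $(i,0)$ and $(0,i)$. They are independent over $\R$. So the linearized operator is invertible in spaces with weight $(a+b)e^{-\nu|\tau|}$, for $\nu\in[\frac18,\frac14]$.

\emph{Step 2. The reduced system for the ridge.} This is
\begin{equation}\label{ode2}
\ddot A=A+\cN(A).
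\end{equation}
Let $\varrho\ge0$ be even, with integral $1$ and support in a small interval $[-r_0,r_0]$. Let $\Phi^0$ correspond to $\alpha=-\lambda\varrho$ and $\beta=3\varrho/\int e^{-r}\varrho$, with $\lambda>0$. For $q\le-r_0$ we have $N_2=3$ and $N_1=-X$, where $X=\lambda e^{2q}\int e^{-2r}\varrho$. There we take $\dot b=2b$, and $P=\dot a/a$ satisfies
$$\dot P=1-P^2-X,\qquad\dot X=2(2-P)X .$$
Follow the unstable curve of the saddle $(P,X)=(1,0)$ into $\{X>0\}$. Initially $\dot P<0$. This persists, because $\ddot P=-\dot X<0$ at a zero of $\dot P$. Also $P$ must reach $-2$, since otherwise $X\to\infty$ and $\dot P\to-\infty$. So the curve is a graph $P=P(X)$ with $P'<0$, and it crosses $P=-2$.

Continue the solution up to $q=0$, which we place at $\tau=0$. As $r_0\to0$, the value of $\dot a/a+\dot b/b$ at that time tends to $P(\lambda)+2$, locally in $C^1$ with respect to $\lambda$. We fix a small $r_0$ and a simple zero $\lambda=\lambda_0$. The rule $b(\tau)=a(-\tau)$ then gives a positive solution on $\R$, with $\dot q\ge c$. We normalize it so that $a\sim e^\tau$ at $-\infty$; there $b\sim Ce^{2\tau}$.

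Consider the linearization in $(A,\lambda)$, for real functions with this symmetry and the same weights as in Step 1. On $\tau\le0$ its admissible solutions are spanned by $\dot A-A$ and by the derivative in $\lambda$ of the family just described. The first changes $q(0)$. The second preserves $q(0)$ and changes $\dot a/a+\dot b/b$ at $\tau=0$. Hence this linearization is invertible.

\emph{Step 3. Existence for $p=2$.} The equation for a link $u(t,\theta_1,\theta_2)$ is
\begin{equation}\label{eq2}
D\cdot\big(Du+\varepsilon\nabla\Phi(Du)\big)=0,\qquad D=(\delta,\partial_t,k'\partial_{\theta_1},k''\partial_{\theta_2}),
\end{equation}
where $\Phi$ is radial in the first two entries. For the ridge we have $\varepsilon=\varepsilon_0$, $\delta=1$ and $k'^2=k''^2=1+\varepsilon$, and we put $\hh=\varepsilon^{1/2}$, $\bar\kappa=0$. For a step in own units we have $\varepsilon=\varepsilon_1$, $k'=1$ and $k''^2=1+\varepsilon$, and we allow every $\delta\in[0,1/k_0]$. If $\kappa_1<\kappa_2$ are the decay rates of the two waves, we put $\hh=\varepsilon$, $\bar\kappa=\kappa_1$ and $\lambda_1=2\kappa_1(\kappa_2-\kappa_1)/\varepsilon$. We treat both cases together as $\varepsilon\to0$, with the understanding that $\varepsilon_0$ is fixed before $\varepsilon_1$.

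With $\tau=\hh t$, let
$$u_0=e^{-\bar\kappa t}(a\cos\theta_1+b\cos\theta_2),\qquad\mathfrak b=e^{-\bar\kappa t}(a+b).$$
Let $\|\cdot\|$ now be the supremum of the $L^4$ norms over unit intervals of $t$, divided by $\mathfrak be^{-\nu|\tau|}$, and let $\|\cdot\|_1$ be the corresponding $W^{1,4}$ norm. Put
\begin{gather*}
\tn w=\|\Pi w\|+\hh^{-1}\|(\partial_t+\bar\kappa)\Pi w\|+\varepsilon^{-1/2}\|(1-\Pi)w\|_1,\\
L_0w=D\cdot Dw-\varepsilon\cN'(A)\Pi w .
\end{gather*}
For the ridge we work with mirror symmetric functions that are even in the phases, and $\lambda$ is an additional unknown. The equation $L_0w=\varepsilon(h_0+\dv h)$ is uniquely solvable, and
\begin{equation}\label{L0}
\tn w\le C\|\Pi(h_0,h)\|+C\varepsilon^{1/2}\|(h_0,h)\|.
\end{equation}
Indeed, the modes in the range of $1-\Pi$ have exponents of modulus at least $2$, while the weight has logarithmic derivative at most $1+o(1)$. On the range of $\Pi$, for the ridge, we use Step 2. For a step we first apply the bounded operator $(\partial_t-\kappa_l)^{-1}$ to the $l$-th component. This gives the linearization of \eqref{ode1}, up to an error $O(\varepsilon)\tn w$, and we use Step 1.

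Next let $\tn w=o(1)$, and let $L$ be the linearization of \eqref{eq2} at $u_0+w$. We claim that
\begin{equation}\label{pert}
(L-L_0)\varphi=\varepsilon(h_0+\dv h),\qquad\|(h_0,h)\|\le C\tn\varphi,\qquad\|\Pi(h_0,h)\|=o(1)\tn\varphi .
\end{equation}
Let $D_0=(\delta,-\bar\kappa,\partial_{\theta_1},\partial_{\theta_2})$, and note that $\delta^2+\bar\kappa^2=1$. The matrix $D^2\Phi$ is bounded and is continuous outside the origin, and $D_0u_0\ne0$ for almost all phases. By dominated convergence,
$$\|D^2\Phi(Du_0+Dw)D\varphi-\bar h\|=o(1)\tn\varphi,\qquad\bar h=D^2\Phi(D_0u_0)D_0\Pi\varphi .$$
Differentiating \eqref{resp} gives $\Pi D_0\cdot\bar h=-\cN'(A)\Pi\varphi$. It remains to treat $(\partial_t+\bar\kappa)\Pi\bar h$. We have $\Pi\bar h=\mathsf M(q)\Pi\varphi$, with $\mathsf M$ continuous on $[-\infty,\infty]$. Split $\mathsf M$ into a uniformly small part and a smooth part that is constant near $\pm\infty$. The first is kept in divergence form, and the second contributes $O(\hh)\tn\varphi$. This proves \eqref{pert}.

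The gradient of $\Phi$ vanishes on $\{\xi_1\xi_2=0\}$, and $u_0$ has the exact rates of the waves at both ends. So the same computation shows that the error of $u_0$ in \eqref{eq2} is $\varepsilon(h_0+\dv h)$ with
$$|(h_0,h)|+\hh^{-1}|\Pi(h_0,h)|\le Ce^{-\bar\kappa t}\min\{a,b\}.$$
The derivative in $\lambda$ is treated likewise. By \eqref{L0}, \eqref{pert} and the contraction principle, \eqref{eq2} has a locally unique solution $u=u_0+w$ with $\tn w=o(1)$. Its linearization is invertible for all $\nu\in[\frac18,\frac14]$. By uniqueness, $u$ is even in each phase and is continuous in $\delta$ on compact sets. We set $\gamma=\varepsilon_1/4$.

\emph{Step 4. Critical points for $p=2$.} The $W^{2,4}$ estimates for equations close to Laplace's equation give $u-u_0=o(\mathfrak b)$ in $C^1$. So for $|\tau|\ge\tau_0$, with $\tau_0$ large and fixed, one wave dominates and $|Du|\ge c\,\mathfrak b$.

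Let $\varphi$ be one of the Jacobi fields $u$, $\hh^{-1}(\partial_t+\bar\kappa)u$, $u_{\theta_1}$, $u_{\theta_2}$. With $\nu=0$, its equation gives $\|(1-\Pi)\varphi\|_1\le C\varepsilon\|\varphi\|_1\le C\varepsilon\|\varphi\|$. Since $\tn w=o(1)$, it follows that $\varphi$ differs from $e^{-\bar\kappa t}$ times the corresponding field in \eqref{basis} by $o(\mathfrak b)$, uniformly. The fields \eqref{basis} span $\mathbb C^2$ at each $\tau$, so the four Jacobi fields are never simultaneously small. Thus $|u|+|\nabla u|\ge c\,\hh\mathfrak b$ everywhere. In particular $Du\ne0$ if $\delta>0$.

Let $\delta=0$. At $\tau=-\tau_0-1$ the function $u$ is $C^2$-close to $u_0$, so there $u_{\theta_l}<0$ for $0<\theta_l<\pi$. This derivative solves a linear equation without lower order terms, vanishes for $\theta_l=0,\pi$, and tends to $0$ as $t\to\infty$. By the strong maximum principle it stays negative. Hence the critical set of $u$ is a compact subset of the four lines $\theta_1,\theta_2\in\{0,\pi\}$, and it has zero capacity.

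\emph{Step 5. The ridge.} Let $p=2$, $\nu=-\frac18$ and $\zeta=\varepsilon\hat\zeta$, and drop the symmetry assumptions of Step 3. By \eqref{pert}, $L(\zeta)$ is a small perturbation of $L_0+2\varepsilon\hat\zeta$. On the range of $\Pi$ the latter is $\varepsilon$ times
$$\partial_\tau^2-1-\cN'(A)+2\hat\zeta .$$
For small $\hat\zeta$ this operator is Fredholm of index zero, and its kernel is the $L^2$ kernel. The essential spectrum of $-\partial_\tau^2+1+\cN'(A)$ is $[1,\infty)$, so the operator is invertible for small $\hat\zeta\ne0$. On functions odd in $\theta_l$ and even in the other phase it is the scalar operator $\partial_\tau^2-1-N_l+2\hat\zeta$, whose root at $0$ is simple. Now (F2) gives the statements on $L(\zeta)^{-1}$, with $\gamma_0=\hh/8$.

At each end the limit operator is $\partial_t^2-\mathcal H$, with $\mathcal H$ self-adjoint on the torus. Its eigenvalues are $\varepsilon$ and $(4+o(1))\varepsilon$, both double, and numbers larger than $3$. So the only solutions of the limit equation with rate within $\hh/2$ of that of the wave are the wave and its phase derivative. The last statement of (iii) follows from (F3).

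We now fix $\varepsilon_0$. Since $|Du|\ge c\,\mathfrak b$, the equation is smooth near $u$, also with respect to $p$. Write
\begin{equation}\label{ansatz}
u=\tilde\am\,\big(\chi_-f(\theta_1)+\chi_+f(\theta_2)+w\big),
\end{equation}
where $\tilde\am$ is the amplitude corresponding to $p$, smoothed near $t=0$. The waves are exact solutions for every $p$. So the implicit function theorem in exponentially weighted H\"older spaces gives $w$ and $\lambda$ for $p$ near $2$. The multiplicities above persist by (F2), and (iii) follows for these $p$.

\emph{Step 6. The steps for $p\ne2$.} Here we need uniformity as $\delta\to0$. Fix $\varepsilon_1$. After a bounded translation and multiplication by a constant, the solution of Step 3 has the form \eqref{ansatz}, with $w=w_\delta$. Let $C^n_\gamma$ denote the spaces with weight $e^{-\gamma|t|}$. We call a solution \eqref{ansatz} \emph{admissible} if $\|w-w_\delta\|_{C^1_\gamma}\le\rho$. We fix $\rho$ so small that admissible solutions satisfy $|u|+|\nabla u|\ge c\,\am$, that $|Du|\ge c\,\am$ for $|t|\ge T_0$ with some fixed $T_0$, and that for $p=2$ only $w_\delta$ is admissible.

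We claim that, for $p$ close to $2$ and all $0<\delta\le1/k_0$, every admissible solution satisfies $\|w-w_\delta\|_{C^1_\gamma}\le\rho/2$ and the a priori estimate in (ii). Consider admissible solutions with $p_n\to2$ and $\delta_n\to\delta$. They solve equations in nondivergence form that are close to Laplace's equation, so they are locally bounded in $W^{2,4}$. Hence $w_n\to w_\delta$ in $C^1_{loc}$.

For $|t|>T_0$ the equation is smooth in $(p,w)$ and is solved by $w=0$ for every $p$. So there $w_n-w_{\delta_n}$ solves a linear equation whose coefficients converge uniformly to those of the limit linearization, and whose source tends to $0$ in the weighted norms. We cut off this function to $|t|>T_0+1$ and use the invertibility from Step 3. This gives $\|w_n-w_{\delta_n}\|_{C^1_\gamma}\to0$.

If the estimate in (ii) failed, there would be solutions $\varphi_n$ of the linearized equations with weighted supremum $1$ and with data of size $o(\delta_n^{|p_n-2|})$. Outside the critical set of the limit link, a subsequence converges locally uniformly. The limit is bounded near this set, which has zero capacity, so it is a Jacobi field everywhere. By Step 3 it is zero.

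Thus $\varphi_n\to0$ uniformly on bounded intervals of $t$. This is clear if $\delta>0$. If $\delta=0$, it follows from the maximum principle \cite[Theorem 8.16]{GT}: the least eigenvalue in \eqref{Lown} is at least $c\delta_n^{|p_n-2|}$, and the terms containing $\varphi_n$ undifferentiated are data of size $O(\delta_n^{1-|p_n-2|})$. Cutting off to the ends as before, we find that the weighted supremum tends to zero. This contradiction proves the claim.

Finally fix $\delta>0$, so that the equation is smooth near admissible solutions. In the interval given by the claim, consider the exponents $p$ for which there is an admissible solution whose linearization is invertible in the weighted H\"older spaces, for all $\gamma'\in[\gamma/2,\gamma]$. This set contains $2$. It is open by the implicit function theorem and the first part of the claim. It is closed by compactness and the second part. So it is the whole interval, and (ii) holds. The bounds for the higher derivatives in \eqref{link} follow from Schauder estimates, the uniform $W^{2,4}$ bound, and $|Du|\ge c\,\delta\am$. \qed

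\end{document}
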